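\documentclass[oneside,leqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Div}{\operatorname{div}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\allowdisplaybreaks

\begin{document}

\title[An ideal gas with rough gradient noise]
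{Global weak solutions to the Navier--Stokes--Fourier system
for an ideal gas with rough gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 60H15, 35Q30; Secondary: 76N10, 60H50, 65M60}
\keywords{Navier--Stokes--Fourier system, ideal gas, gradient noise,
Kraichnan model, structure-preserving scheme, De Giorgi iteration}

\begin{abstract}
We prove that the three-dimensional Navier--Stokes--Fourier system for a
polytropic ideal gas has global weak martingale solutions when it is advected
by Kraichnan noise of small H\"older exponent. The data may be large and the
noise arbitrarily weak. No cold pressure or radiation is added. The viscosity
may be constant, while the heat conductivity grows like a power of the
temperature. The solutions conserve total energy, satisfy the local entropy
inequality, contain no vacuum, and have bounded density at almost every time.
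They are limits of a semi-discrete scheme in which auxiliary variables match
the quadratic variation against the It\^o correction and return the mismatch
as heat. Compactness comes from a De Giorgi iteration driven by anomalous
regularization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Random transport is a common way of representing the small scales of a
turbulent flow. The resulting gradient noise rearranges the fluid without
supplying energy, so the classical balance laws are formally unaffected. It is
therefore a delicate question whether such a noise can improve the solution
theory of a fluid model \cite{FL}. For incompressible flows there are now
several positive answers, for example \cite{Ag,CM}. This paper gives one for
the standard model of a viscous, heat-conducting gas.

On $(0,T)\times\T^3$, with $T>0$ arbitrary, we consider the system
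\begin{equation}\label{eq:NSF}
\begin{aligned}
 d\rho+\Div(\rho u)\,dt+\sum_{\ell\in L}\Div(\rho\sigma_\ell)\circ dW^\ell&=0,\\
 d(\rho u)+\bigl(\Div(\rho u\otimes u)+\nabla(R\rho\theta)\bigr)dt
 +\sum_{\ell\in L}\Div(\rho u\otimes\sigma_\ell)\circ dW^\ell&=\Div\bS\,dt,\\
 d(\rho\theta)+\bigl(\Div(\rho\theta u)+R\rho\theta\Div u\bigr)dt
 +\sum_{\ell\in L}\Div(\rho\theta\sigma_\ell)\circ dW^\ell
 &=\bigl(\Div(\kappa(\theta)\nabla\theta)+\bS:\nabla u\bigr)dt
\end{aligned}
\end{equation}
for the density $\rho$, velocity $u$, and temperature $\theta$. The specific
heat is normalized to one, and the pressure is $R\rho\theta$ with any $R>0$.
The stress is Newtonian,
\[
 \bS=\mu(\theta)\,\bD u+\zeta(\theta)\Div u\,\mathbb I,\qquad
 \bD u=\nabla u+\nabla u^\top-\tfrac23\Div u\,\mathbb I .
\]
The $W^\ell$ are independent Wiener processes. The divergence-free fields
$\sigma_\ell$ are the Fourier modes of a Kraichnan velocity \cite{Kr} with
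intensity $D>0$ and H\"older exponent $\alpha$; see
Subsection~\ref{sec:notation}.

In It\^o form, each Stratonovich term gives rise to a correction $\nu\Delta$
acting on the transported quantity. Formally, the total energy
$\int(\frac12\rho|u|^2+\rho\theta)$ is constant, and the entropy density
$\eta=\rho\log\theta-R\rho\log\rho$ satisfies
\begin{equation}\label{eq:entropy}
 d\eta+\Bigl(\Div(\eta u)-\Div\frac{\kappa\nabla\theta}{\theta}
 -\nu\Delta\eta\Bigr)dt+\sum_{\ell\in L}\sigma_\ell\cdot\nabla\eta\,dW^\ell
 =\Sigma\,dt,\qquad
 \Sigma:=\frac{\bS:\nabla u}{\theta}+\frac{\kappa|\nabla\theta|^2}{\theta^2}.
\end{equation}
The coefficient $\nu$ does not appear in $\Sigma$, because the dissipation
produced by $\nu\Delta$ is cancelled by the quadratic variation. The balance
laws thus give the same bounds as without noise. For an ideal gas these
control the density only in $L\log L$. They do not exclude concentration of
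the kinetic energy or the pressure, and they do not make the flux $\eta u$
integrable. Nor do they give compactness of the temperature where the density
vanishes.

For these reasons, the existence of global weak solutions for an ideal gas
with large data is a long-standing open problem. Without noise, global
solutions are known near equilibrium or for small energy \cite{MN,Ho,HL}. The
large-data theories all change the equation of state. Feireisl \cite{Fe} adds
a pressure of order $\rho^\gamma$ with $\gamma>3/2$. Feireisl and Novotn\'y
\cite{FN} treat a gas that degenerates at high density, together with
radiation. Bresch and Desjardins \cite{BD} use a singular cold pressure and
special density-dependent viscosities. For the barotropic law $\rho^\gamma$,
the range $\gamma>3/2$ of \cite{Li,FNP} was recently extended to $\gamma>4/3$
in \cite{HPZ}; see also \cite{LZ}. The bounds available for an ideal gas
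correspond to the endpoint $\gamma=1$.

The stochastic theory has so far needed the same kind of hypotheses. Breit and
Feireisl \cite{BF} construct martingale solutions under random forcing, with
constitutive laws of the type used in \cite{FN}. For gradient noise, weak
solutions are known for the barotropic system with $\gamma>3/2$, first for
constant fields $\sigma_\ell$ \cite{BFHZ} and then for finitely many smooth
ones \cite{BFHM}.

\medskip

We solve the existence problem for the ideal gas in the presence of rough
noise. Suppose that $\mu$ is comparable to $(1+\theta)^a$ and $\kappa$ to
$(1+\theta)^b$, where
\begin{equation}\label{eq:range}
 0\le a\le1,\qquad b>1+a,\qquad
 0<\alpha<\frac{2-5\lambda}{14},\qquad \lambda:=\frac{1-a}{b}.
\end{equation}
Theorem~\ref{thm:main} states that \eqref{eq:NSF} then has a weak martingale
solution for every $D>0$ and all data with finite mass, energy and entropy,
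the density and temperature being positive almost everywhere. The notion of
solution is that of \cite{FN}: total energy is conserved and
\eqref{eq:entropy} holds as an inequality. In addition, there is no vacuum at
any time, and $\rho(t)\in L^\infty(\T^3)$ for almost every $t$.

The range \eqref{eq:range} contains the transport coefficients of \cite{FN}
($\frac25<a\le1$, $b=3$) if $\alpha\le\frac1{14}$. It contains constant
viscosity with $b=3$ if $\alpha<\frac1{42}$. To our knowledge, this is the
first global existence theorem for weak solutions of the three-dimensional
ideal gas with general large data, with or without noise. It does not settle
the deterministic problem, since our bounds degenerate as $D\to0$.

Our approximations follow a design principle of Christiansen and Karlsen
\cite{CK}, who treated scalar equations and built on \cite{FKP}. They
introduce auxiliary variables $q_\ell$ whose squares give the discrete
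quadratic variation, and they balance these against the It\^o correction up to
a remainder of fixed sign. The resulting energy estimate, which can be made
pathwise, excludes explosion by a Khasminskii argument. Here $q_\ell$ is a
density-weighted projection of $\sigma_\ell\cdot\nabla u$, and the remainder is
inserted as a heat source. The scheme then conserves energy and produces
entropy along every path.

The second ingredient is that the cancellation fails, with a favourable sign,
in negative Sobolev norms. This \emph{anomalous regularization} is due to Coghi
and Maurelli \cite{CM} and Galeati, Grotto and Maurelli \cite{GGM}. It was
developed further in \cite{DGP}, on the torus in \cite{Ro,LT}, and for
equations with a random drift in \cite{GLP}. We apply it to bounded truncations
of the density, where the same cancellation controls the renormalization
defect. The estimates are strong enough for a De Giorgi iteration, although the
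drift is compressible and only of Sobolev class; see \cite{HWW} for a
stochastic De Giorgi method in the uniformly parabolic case. They also show
that the indicator function of the vacuum is too regular to be nontrivial.

\medskip

Section~\ref{sec:prelim} collects the stochastic tools and the notation.
Section~\ref{sec:model} treats the continuity equation with a given velocity.
Section~\ref{sec:scheme} introduces the scheme for the full system and proves
its stability, and Section~\ref{sec:limit} passes to the limit. Local
solvability of the scheme is proved in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stochastic background}

All stochastic bases $(\Omega,\F,\{\F_t\},\P)$ satisfy the usual conditions.
We use three standard results. The first is a special case of
\cite[Thm.~4.2.4]{LR}.

\begin{theorem}[Variational well-posedness]\label{thm:var}
Let $V\subset H\subset V^*$ be a Gelfand triple of separable Hilbert spaces.
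Let $\mathcal A:V\to V^*$ and finitely many $\mathcal B_\ell:V\to H$ be
Lipschitz, and suppose that, for some $c>0$,
\[
 2\langle\mathcal AU-\mathcal AU',U-U'\rangle
 +\sum_\ell\|\mathcal B_\ell U-\mathcal B_\ell U'\|_H^2
 \le-c\|U-U'\|_V^2+C\|U-U'\|_H^2 .
\]
Then $dU=\mathcal AU\,dt+\sum_\ell\mathcal B_\ell U\,dW^\ell$ has, for each
$U(0)\in H$, a unique adapted solution in
$L^2(\Omega;C([0,T];H))\cap L^2(\Omega\times(0,T);V)$.
\end{theorem}

\begin{lemma}[Khasminskii's lemma \cite{Kh}]\label{lem:Kh}
Let $X\ge0$ be progressively measurable on $I=[t_0,t_1]$. If
$\E[\int_s^{t_1}X\,dt\mid\F_s]\le A$ for all $s\in I$, then
$\E(\int_IX\,dt)^n\le n!\,A^n$ for all $n\in\mathbb N$.
\end{lemma}

This follows by writing the power as $n!$ times an integral over ordered times
and conditioning successively.

\begin{lemma}[{Convergence of It\^o integrals \cite[Lem.~2.1]{DGT}}]
\label{lem:DGT}
Let $W_N$ and $W$ be countable families of independent Wiener processes on one
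probability space, each with its own filtration. Let $H_N$ and $H$ be
progressively measurable for the respective filtrations. Suppose that, in
probability, $W_N^\ell\to W^\ell$ in $C([0,T])$ for each $\ell$ and $H_N\to H$
in $L^2(0,T;\ell^2)$. Then
$\sum_\ell\int_0^\cdot H_N^\ell\,dW_N^\ell\to\sum_\ell\int_0^\cdot H^\ell\,dW^\ell$
in $L^2(0,T)$ in probability.
\end{lemma}

\subsection{Notation and the noise}\label{sec:notation}

The torus $\T^3=(\R/2\pi\Z)^3$ carries normalized Lebesgue measure. Integrals
without a domain are over $\T^3$, and $\|\cdot\|_p$ is the norm of
$L^p(\T^3)$. We set $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and
$\|w\|_{H^r}^2=\sum_\xi\langle\xi\rangle^{2r}|\hat w(\xi)|^2$. The heat
semigroup $P_\tau=\exp(\tau\Delta)$ acts on periodic functions by convolution
with the Gaussian kernel $J_\tau$ on $\R^3$.

For $\bk\in\Z^3\setminus\{0\}$, let $c_\bk=D|\bk|^{-3-2\alpha}$ and let
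$\Pi_\bk$ be the orthogonal projection onto $\bk^\perp$. Choose one
representative of each pair $\pm\bk$, and an orthonormal basis
$v_{\bk,1},v_{\bk,2}$ of $\bk^\perp$. The family $\{\sigma_\ell\}_{\ell\in L}$
consists of the fields
\[
 \sqrt{2c_\bk}\,v_{\bk,i}\cos(\bk\cdot x),\qquad
 \sqrt{2c_\bk}\,v_{\bk,i}\sin(\bk\cdot x).
\]
Thus $\Div\sigma_\ell=0$ and $\sum_\ell\|\sigma_\ell\|_\infty^2<\infty$. Let
$L_N$ index the fields with $|\bk|\le N$. Then
\begin{equation}\label{eq:cov}
 \sum_{\ell\in L_N}\sigma_\ell(x)\otimes\sigma_\ell(y)
 =\sum_{0<|\bk|\le N}c_\bk\Pi_\bk\,\mathrm e^{i\bk\cdot(x-y)},\qquad
 \sum_{\ell\in L_N}\sigma_\ell(x)\otimes\sigma_\ell(x)=2\nu_N\mathbb I,
\end{equation}
where $\nu_N=\frac13\sum_{0<|\bk|\le N}c_\bk$. The second identity follows from
the symmetries of the lattice. We put $\nu=\lim_N\nu_N$ and
$\eps_N=\nu-\nu_N>0$. Our approximations truncate the noise but keep the full
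correction $\nu\Delta$.

A \emph{variational solution} is one in the class of Theorem~\ref{thm:var} with
$H=L^2$ and $V=H^1$.

\begin{lemma}[Chain rule]\label{lem:chain}
Let $U$ be an $\R^n$-valued variational solution of
\begin{equation}\label{eq:generic}
 dU=(\nu\Delta U+\Div F+G)\,dt-\sum_{\ell\in L_N}\sigma_\ell\cdot\nabla U\,dW^\ell,
\end{equation}
with progressively measurable $F,G\in L^2(\Omega\times(0,T)\times\T^3)$. If
$\Phi\in C^2(\R^n)$ has bounded second derivatives, then, weakly in $x$,
\[
 d\Phi(U)=\Bigl(\nu\Delta\Phi(U)
 -\eps_N\sum_{i=1}^3\Phi''(U)(\partial_iU,\partial_iU)
 +\Phi'(U)(\Div F+G)\Bigr)dt
 -\sum_{\ell\in L_N}\sigma_\ell\cdot\nabla\Phi(U)\,dW^\ell .
\]
\end{lemma}

\begin{proof}
We use It\^o's formula for variational solutions \cite[Prop.~A.1]{DHV}, whose
proof by spatial mollification applies equally to systems. The term
$\nu\Delta U$ contributes
$\nu\Delta\Phi(U)-\nu\sum_i\Phi''(\partial_iU,\partial_iU)$. By
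\eqref{eq:cov}, the quadratic variation contributes
$\nu_N\sum_i\Phi''(\partial_iU,\partial_iU)$.
\end{proof}

\section{A model problem: the continuity equation}\label{sec:model}

The effect of the noise is already visible in the linear equation
\begin{equation}\label{eq:CE}
 d\rho+\Div(\rho u)\,dt+\sum_{\ell\in L_N}\sigma_\ell\cdot\nabla\rho\,dW^\ell
 =\nu\Delta\rho\,dt .
\end{equation}
In this section the velocity is given, and may depend on the noise in any
adapted way.

\begin{assumption}\label{ass:model}
Let $1<p_t\le2$, $\frac32<p_x\le2$, and $0<\alpha<1-\frac3{2p_x}$. The field
$u$ is progressively measurable and bounded in $C^1(\T^3)$. The function
$g:=1+\|\nabla u\|_{p_x}$ satisfies $\int_0^Tg^{p_t}dt\le C_0$ almost surely.
Finally, $\rho$ is a variational solution of \eqref{eq:CE} with values in a
compact subset of $(0,\infty)$ and with deterministic mass $\bar\rho=\int\rho$.
\end{assumption}

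Fix $r$ with $\frac3{2p_x}<r<1-\alpha$, and set
\[
 \varsigma=1-\alpha-r,\qquad \gamma_0=1-\tfrac{2r}3,\qquad
 \gamma_1=1-\tfrac1{p_x},\qquad\text{so that}\quad
 r>\tfrac34,\quad 0<\gamma_0<\gamma_1\le\tfrac12 .
\]
Constants in this section depend on $D$, $T$, $C_0$, $\bar\rho$ and the
exponents. They do not depend on $N$, or on the pointwise bounds for $\rho$ and
$u$.

\subsection{Renormalization}

For $\beta\in C^2([0,\infty))$, Lemma~\ref{lem:chain} shows that
$w=\beta(\rho)$ satisfies
\begin{equation}\label{eq:w}
 dw=\bigl(\nu\Delta w-\Div(wu)-(\rho\beta'-\beta)\Div u
 -\eps_N\beta''|\nabla\rho|^2\bigr)dt
 -\sum_{\ell\in L_N}\sigma_\ell\cdot\nabla w\,dW^\ell .
\end{equation}
The stochastic term has zero spatial mean. Hence, for $B\in C^2([0,\infty))$,
almost surely for all $s\le t$,
\begin{equation}\label{eq:B}
 \int B(\rho(t))+\eps_N\int_s^t\!\!\int B''(\rho)|\nabla\rho|^2
 =\int B(\rho(s))-\int_s^t\!\!\int(\rho B'-B)\Div u .
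\end{equation}
For a level $k\ge0$, define
\[
 A_k(t)=|\{\rho(t)>k\}|,\qquad Y_k(t)=\int(\rho(t)-k)_+ .
\]
Take for $B$ the function that vanishes on $[0,k]$ and has as second derivative
a probability density on $[k,k+1/n]$. Then
$0\le zB'-B\le(k+1/n)\one_{z>k}$. Letting $n\to\infty$ in \eqref{eq:B} and
using H\"older's inequality, we get
\begin{equation}\label{eq:growth}
 Y_k(t)\le Y_k(s)+Ck\int_s^tg\,A_k^{\gamma_1}\,dt' .
\end{equation}

\subsection{Regularity estimates}

The first lemma is a periodic version of the estimate in \cite{CM,GGM}; compare
\cite{Ro,LT}. We include a short proof of the form we need. It uses an
inversion familiar from fractional Hardy inequalities \cite{FS}.

\begin{lemma}\label{lem:lattice}
There are $c,C>0$ such that, for all $N$ and $w\in H^1$,
\[
 \sum_{\ell\in L_N}\|\sigma_\ell\cdot\nabla w\|_{H^{-\varsigma}}^2
 -2\nu\|\nabla w\|_{H^{-\varsigma}}^2\le-c\|w\|_{H^r}^2+C\|w\|_2^2 .
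\]
\end{lemma}

\begin{proof}
By \eqref{eq:cov},
\[
 \sum_{\ell\in L_N}|\widehat{\sigma_\ell\cdot\nabla w}(\xi)|^2
 =\sum_{0<|\bk|\le N}c_\bk|\Pi_\bk\xi|^2|\hat w(\xi-\bk)|^2 .
\]
We enlarge the sum to all $\bk\ne0$, and use $\Pi_\bk\xi=\Pi_\bk(\xi-\bk)$ and
$\sum_\bk c_\bk|\Pi_\bk\xi|^2=2\nu|\xi|^2$. The left-hand side in the lemma is
then at most $\sum_\xi\mathcal L(\xi)|\hat w(\xi)|^2$, where
\[
 \mathcal L(\xi)=\sum_{\bk\ne0}c_\bk|\Pi_\bk\xi|^2
 \bigl(\langle\xi+\bk\rangle^{-2\varsigma}-\langle\xi\rangle^{-2\varsigma}\bigr).
\]
It suffices to show that $|\xi|^{-2r}\mathcal L(\xi)$ has a negative limit as
$|\xi|\to\infty$. With $n=|\xi|$ and $v_n=\xi/n$,
\[
 n^{-2r}\mathcal L(\xi)=\frac D{n^3}\sum_{z\in n^{-1}\Z^3\setminus\{0\}}
 \frac{|\Pi_zv_n|^2}{|z|^{3+2\alpha}}
 \Bigl((n^{-2}+|v_n+z|^2)^{-\varsigma}-(n^{-2}+1)^{-\varsigma}\Bigr).
\]
Since $|\Pi_zv_n|\le\min\{1,|v_n+z|\}$ and $\varsigma<1$, the summand is
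bounded by $C|z|^{-3-2\alpha}\min\{|z|,1\}$. This majorant is integrable
because $0<\alpha<\frac12$. It also dominates, up to a constant, the step
functions that represent the Riemann sums. Along any sequence with $v_n\to v$,
the sums therefore converge to $DI$, where, with $y=v+z$,
\[
 I=\int_{\R^3}\frac{|v\times y|^2}{|y-v|^{5+2\alpha}}
 \bigl(|y|^{-2\varsigma}-1\bigr)\,dy .
\]
The number $I$ does not depend on the unit vector $v$. Substituting
$y\mapsto y/|y|^2$ in the part $|y|>1$ gives
\[
 I=\int_{|y|<1}\frac{|v\times y|^2}{|y-v|^{5+2\alpha}}
 \bigl(|y|^{-2\varsigma}-1\bigr)\bigl(1-|y|^{2\varsigma+2\alpha-5}\bigr)\,dy<0 .
 \qedhere
\]
\end{proof}

When this is applied to \eqref{eq:w}, the defect
$\eps_N\beta''|\nabla\rho|^2$ is only integrable and has no sign. For bounded
$\beta$ it can be controlled by \eqref{eq:B}.

\begin{lemma}\label{lem:reg}
Let $\beta,B\in C^2([0,\infty))$, $k\ge0$ and $\Lambda\ge1$ satisfy, for $z>0$,
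\[
 0\le\beta\le1,\qquad B\ge0,\qquad|\beta''|\le B'',\qquad
 \beta+|z\beta'|+|zB'-B|\le\Lambda\one_{z>k}.
\]
Then, for all stopping times $S_1\le S_2\le T$,
\[
 \E\int_{S_1}^{S_2}\|\beta(\rho)\|_{H^r}^2\,dt\le
 C\,\E\Bigl[\one_{S_1<S_2}\int(\beta+B)(\rho(S_1))
 +\Lambda\int_{S_1}^{S_2}g\,A_k^{\gamma_1}\,dt\Bigr].
\]
\end{lemma}

\begin{proof}
Let $w=\beta(\rho)$ and $\tau>0$. Since $P_{\tau/2}$ maps $L^1$ and $H^{-1}$
into $L^2$, we may apply It\^o's formula to $\|P_{\tau/2}w\|_2^2$. The
stochastic integral is a square-integrable martingale. By \eqref{eq:w}, the
drift equals
\begin{multline*}
 \sum_{\ell\in L_N}\|P_{\tau/2}(\sigma_\ell\cdot\nabla w)\|_2^2
 -2\nu\|P_{\tau/2}\nabla w\|_2^2+2\int wu\cdot\nabla P_\tau w\\
 -2\int\bigl((\rho\beta'-\beta)\Div u+\eps_N\beta''|\nabla\rho|^2\bigr)P_\tau w .
\end{multline*}
Because $\nabla J_\tau$ is odd, the third term equals
\[
 \int\!\!\int_{\R^3}w(x)\,w(x-z)\bigl(u(x)-u(x-z)\bigr)\cdot\nabla J_\tau(z)\,dz\,dx .
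\]
We have $0\le w\le\one_{\rho>k}$,
$\|u-u(\cdot-z)\|_{p_x}\le|z|g$, and $\int_{\R^3}|z||\nabla J_\tau|\,dz=3$. The
third term is therefore at most $3gA_k^{\gamma_1}$. As $0\le P_\tau w\le1$, the
last term is at most
$C\Lambda gA_k^{\gamma_1}+2\eps_N\int B''|\nabla\rho|^2$. By \eqref{eq:B},
\[
 \eps_N\int_{S_1}^{S_2}\!\!\int B''|\nabla\rho|^2\le
 \one_{S_1<S_2}\int B(\rho(S_1))+C\Lambda\int_{S_1}^{S_2}gA_k^{\gamma_1}\,dt .
\]
None of these bounds depends on $\tau$. Now
$\langle\xi\rangle^{-2\varsigma}$ is the average of
$\exp(-\tau|\xi|^2)$ with respect to the gamma distribution of shape
$\varsigma$. We integrate over $(S_1,S_2)$, take expectations, and average over
$\tau$. The first two terms of the drift become the left-hand side of
Lemma~\ref{lem:lattice}. The claim follows, since
$\|w\|_2^2\le gA_k^{\gamma_1}$ and
$\|w(S_1)\|_{H^{-\varsigma}}^2\le\int\beta(\rho(S_1))$.
\end{proof}

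The following consequence will exclude vacuum.

\begin{corollary}\label{cor:vac}
For $\delta>0$, let $\beta_\delta(z)=z/(\delta+z)$ and
$V_\delta(t)=\int\delta/(\delta+\rho(t))$. With $C$ independent of $\delta$,
\[
 \E\int_0^T\|\beta_\delta(\rho)\|_{H^r}^2\,dt\le C,\qquad
 V_\delta(t)\le V_\delta(s)+C(t-s)^{1-1/p_t}\quad(s\le t).
\]
\end{corollary}

\begin{proof}
The function $B=1-\beta_\delta$ is convex, and $|zB'-B|\le1$. Apply
Lemma~\ref{lem:reg} with $k=0$ and $\Lambda=3$ for the first bound, and
\eqref{eq:B} for the second.
\end{proof}

\subsection{Boundedness of the density}

We first sum Lemma~\ref{lem:reg} over levels. This is where
$\gamma_0<\gamma_1$ is needed.

\begin{lemma}\label{lem:levels}
For $0<l\le k$ and stopping times $S_1\le S_2\le T$,
\[
 \E\int_{S_1}^{S_2}\Bigl(\frac{Y_{k+l}}l\Bigr)^{\gamma_0}dt\le
 C\,\E\Bigl[\one_{S_1<S_2}\frac{Y_k(S_1)}l
 +\frac kl\int_{S_1}^{S_2}g\,\Bigl(\frac{Y_k}l\Bigr)^{\gamma_1}dt\Bigr].
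\]
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on
$[1,\infty)$. For $i\ge0$, put $l_i=2^il$, $k_i=k+l_i/2$, and
\[
 \beta(z)=\chi\Bigl(\frac{z-k_i}{l_i/2}\Bigr),\qquad
 B(z)=\int_0^z(z-y)|\beta''(y)|\,dy .
\]
Lemma~\ref{lem:reg} applies at the level $k_i$ with $\Lambda=Ck/l$. Moreover,
$\beta+B\le C(z-k)_+/l_i$ and $A_{k_i}\le2Y_k/l_i$. The Sobolev embedding
$H^r\subset L^{2/\gamma_0}$ gives
$A_{k+l_i}^{\gamma_0}\le C\|\beta(\rho)\|_{H^r}^2$. Hence
$\E\int_{S_1}^{S_2}A_{k+l_i}^{\gamma_0}dt$ is at most $2^{-i\gamma_1}$ times an
expression of the form on the right-hand side of the lemma. Since
$Y_{k+l}=\int_{k+l}^\infty A_z\,dz\le\sum_il_iA_{k+l_i}$ and $\gamma_0<1$,
\[
 (Y_{k+l}/l)^{\gamma_0}\le\sum_{i\ge0}2^{i\gamma_0}A_{k+l_i}^{\gamma_0}.
\]
The series $\sum_i2^{i(\gamma_0-\gamma_1)}$ converges, which proves the lemma.
\end{proof}

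\begin{theorem}[Bounded density at almost every time]\label{thm:Linfty}
Under Assumption~\ref{ass:model},
\[
 \E\int_0^T\|\rho(t)\|_\infty^p\,dt\le C
 \qquad\text{for}\quad
 0<p<p_*:=p_t\Bigl(\frac{2(1-\alpha)}3-\frac1{p_x}\Bigr).
\]
\end{theorem}

\begin{proof}
Choose $r$ close to $1-\alpha$ and $\delta>0$ small, so that
$p':=p_t(\gamma_1-\gamma_0-4\delta)>p$. For large $M$ and $j\ge0$, define
\[
 k_j=M(2-2^{-j}),\qquad Z_j=\frac{Y_{k_j}}M,\qquad
 d_j=\Bigl(\frac{\bar\rho}M\Bigr)^{(1+\delta)^j},\qquad
 \tau_j=d_j^{\,1-\gamma_0-2\delta}.
\]
The $d_j$ decay faster than geometrically. If $M$ is large, then
$\tau_{j+1}\le\tau_j/2$ and $2^jd_j^\delta$ is as small as we wish, for all
$j$. Fix $t^*\in[\tau_0,T]$, put $I_j=[t^*-\tau_j,t^*]$, and consider the events
\[
 H_j=\Bigl\{\sup_{I_j}Z_j\le d_j\Bigr\},\qquad
 G_j=\Bigl\{\int_{I_j}g\,dt\le d_j^{\,1-\gamma_1+2\delta}\Bigr\}.
\]
The event $H_0$ is certain by conservation of mass. On $\bigcap_jH_j$ we have
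$\rho(t^*)\le2M$.

Let $T_j$ be the first time $t\in I_j$ at which $Z_j(t)>d_j$ or
$\int_{t^*-\tau_j}^tg>d_j^{\,1-\gamma_1+2\delta}$, and let $T_j=t^*$ if there
is no such time. Put $X=Z_{j+1}^{\gamma_0}\one_{t<T_j}$ on $I_j$. Given
$s\in I_j$ and an event in $\F_s$, we use Lemma~\ref{lem:levels} with $k=k_j$,
$l=2^{-j-1}M$, and $S_1=s$. We take $S_2=\max\{s,T_j\}$ on the event and
$S_2=s$ off it. This gives
\[
 \E\Bigl[\int_s^{t^*}X\,dt\Bigm|\F_s\Bigr]
 \le C4^j\bigl(d_j+d_j^{\,1+2\delta}\bigr)\le C4^jd_j .
\]

On $H_j\cap G_j$ we have $T_j=t^*$, and $A_{k_{j+1}}\le2^{j+1}d_j$ on $I_j$. By
\eqref{eq:growth}, for $s\le t$ in $I_j$,
\[
 Z_{j+1}(t)\le Z_{j+1}(s)+C2^jd_j^{\,1+2\delta}\le Z_{j+1}(s)+\tfrac12d_{j+1}.
\]
If in addition $H_{j+1}$ fails, then $Z_{j+1}>d_{j+1}/2$ throughout
$I_j\setminus I_{j+1}$. In that case
\[
 \int_{I_j}X\,dt\ge\tfrac14\tau_jd_{j+1}^{\gamma_0}\ge\tfrac14d_j^{\,1-\delta}.
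\]
Lemma~\ref{lem:Kh}, with a fixed $n\ge1/\delta$, and Markov's inequality yield
\[
 \P\bigl((H_j\cap G_j)\setminus H_{j+1}\bigr)\le n!\,(C4^jd_j^\delta)^n
 \le C4^{jn}d_j .
\]
Off $G_j$, the average of $g$ over $I_j$ exceeds
$d_j^{-(\gamma_1-\gamma_0-4\delta)}$. By the inequalities of Markov and Jensen,
and Fubini's theorem,
\[
 \int_{\tau_0}^T\P(G_j^c)\,dt^*\le d_j^{\,p'}\,\E\int_0^Tg^{p_t}dt\le Cd_j^{\,p'}.
\]
Finally, $p'\le1-2\gamma_0-8\delta$, so $\tau_0\le d_0^{\,p'}$. Summing over
$j$, we obtain
\[
 \int_0^T\P\bigl(\|\rho(t)\|_\infty>2M\bigr)\,dt\le CM^{-p'}
\]
for all large $M$. Since $p<p'$, the theorem follows.
\end{proof}

\section{A structure-preserving scheme for the full system}\label{sec:scheme}

We return to \eqref{eq:NSF} and write $e=\rho\theta$. The entropy density is
the concave function
\[
 \eta=\eta(\rho,e)=\rho\log(e/\rho)-R\rho\log\rho .
\]

\begin{assumption}\label{ass:main}
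The exponents satisfy \eqref{eq:range}. The functions $\mu,\zeta,\kappa$ are
locally Lipschitz on $(0,\infty)$, and there are $c,C>0$ with
\[
 c\le\frac{\mu(\theta)}{(1+\theta)^a}\le C,\qquad
 0\le\frac{\zeta(\theta)}{(1+\theta)^a}\le C,\qquad
 c\le\frac{\kappa(\theta)}{(1+\theta)^b}\le C .
\]
The data are deterministic, $\rho_0>0$ and $\theta_0>0$ almost everywhere, and
\[
 \rho_0\bigl(1+|u_0|^2+\theta_0+|\log\rho_0|+|\log\theta_0|\bigr)\in L^1(\T^3).
\]
\end{assumption}

We put $\bar\rho=\int\rho_0$,
$E_0=\int(\frac12\rho_0|u_0|^2+\rho_0\theta_0)$, and
$\eta_0=\eta(\rho_0,\rho_0\theta_0)$. Three primitives will be needed:
\[
 K(\theta)=\int_1^\theta\kappa(z)\,dz,\qquad
 K_1(\theta)=\int_1^\theta\frac{\kappa(z)}z\,dz,\qquad
 K_2(\theta)=\int_1^\theta\frac{\sqrt{\kappa(z)}}z\,dz .
\]
The map $K_2:(0,\infty)\to\R$ is bijective. With $f=K_2(\theta)$, the quantity
$\log\theta$ is a Lipschitz function of $f$, and
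\begin{equation}\label{eq:f}
 |\log\theta|\le C|f|,\qquad (1+\theta)^b+|K_1(\theta)|\le C(1+f^2).
\end{equation}

\subsection{The semi-discrete formulation}

Let $X_N$ be the space of $\R^3$-valued trigonometric polynomials with
frequencies $|\xi|\le N$, equipped with the $L^2$ norm. For $0<h\le1$, let
$\Delta_h=(P_h-I)/h$. We seek $\rho,e>0$ and $u,q_\ell\in X_N$ such that, for
all $\varphi\in C^\infty(\T^3)$ and $\psi\in X_N$,
\begin{subequations}\label{eq:scheme}
\begin{align}
 d\int\rho\varphi&=\int(\rho u\cdot\nabla\varphi+\nu\rho\Delta\varphi)\,dt
 +\sum_{\ell\in L_N}\int\rho\,\sigma_\ell\cdot\nabla\varphi\;dW^\ell,
 \label{eq:s1}\\
 d\int\rho u\cdot\psi&=\int\bigl((\rho u\otimes u-\bS):\nabla\psi
 +Re\Div\psi+\nu\rho u\cdot\Delta\psi\bigr)dt
 +\sum_{\ell\in L_N}\int\rho u\cdot(\sigma_\ell\cdot\nabla\psi)\;dW^\ell,
 \label{eq:s2}\\
 de&=\bigl(\nu\Delta e-\Div(eu)-Re\Div u+\Delta_hK(\theta)+Q\bigr)dt
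 -\sum_{\ell\in L_N}\sigma_\ell\cdot\nabla e\,dW^\ell,\label{eq:s3}\\
 \int\rho\,q_\ell\cdot\psi&=\int\rho\,(\sigma_\ell\cdot\nabla u)\cdot\psi,
 \qquad\ell\in L_N.\label{eq:s4}
\end{align}
\end{subequations}
Here $\theta=e/\rho$, and the heat source is
\begin{equation}\label{eq:Q}
 Q=\bS:\nabla u+\eps_N\rho|\nabla u|^2
 +\frac12\sum_{\ell\in L_N}\rho\,|\sigma_\ell\cdot\nabla u-q_\ell|^2\ge0 .
\end{equation}
Equation \eqref{eq:s1} is the weak form of \eqref{eq:CE}. The surplus
diffusion $\eps_N\Delta$ acts on all conserved variables alike, as in
entropy-compatible regularizations of the Euler equations \cite{GP}. The
nonlocal heat conduction makes \eqref{eq:s3} semilinear.

The initial values are $\rho(0)=P_{1/N}\rho_0$,
$e(0)=P_{1/N}(\rho_0\theta_0)$, and the element $u(0)\in X_N$ with
\[
 \int\rho(0)u(0)\cdot\psi=\int P_{1/N}(\rho_0u_0)\cdot\psi,\qquad\psi\in X_N .
\]
Both $\rho(0)$ and $e(0)$ are smooth and strictly positive. The initial kinetic
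energy equals
\[
 \sup_{\psi\in X_N}\int\rho_0\bigl(u_0\cdot P_{1/N}\psi
 -\tfrac12P_{1/N}|\psi|^2\bigr).
\]
By Jensen's inequality it is at most $\frac12\int\rho_0|u_0|^2$. It converges
to this value, because trigonometric polynomials are dense in
$L^2(\rho_0\,dx)$. Denote the initial total energy by $E_N$. Applying Jensen's
inequality also to $\eta$, we have
\begin{equation}\label{eq:init}
 E_N\le E_0,\qquad E_N\to E_0,\qquad\eta(0)\ge P_{1/N}\eta_0 .
\end{equation}

\subsection{Well-posedness and stability}

Appendix~\ref{sec:app} shows that, for each $A>\|u(0)\|_2$, the scheme has a
solution up to the time
\[
 S_A=\inf\{t:\|u(t)\|_2\ge A\}\wedge T .
\]
On $[0,S_A]$ the functions $\rho$ and $e$ are variational solutions with values
in a compact subset of $(0,\infty)$ that does not depend on $h$. The next two
lemmas hold on this interval. The first is the analogue of the cancellation
identity in \cite{CK}.

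\begin{lemma}[Pathwise kinetic energy balance]\label{lem:kinetic}
The martingale part of $du$ is $-\sum_\ell q_\ell\,dW^\ell$, and
\[
 d\int\tfrac12\rho|u|^2=\int(Re\Div u-Q)\,dt .
\]
\end{lemma}

\begin{proof}
Define the operator $M_\rho$ on $X_N$ by
$\int M_\rho v\cdot\psi=\int\rho v\cdot\psi$, and put $y=M_\rho u$. The
differentials of $M_\rho$ and $y$ are given by \eqref{eq:s1} and \eqref{eq:s2}.
Since $u=M_\rho^{-1}y$, the martingale parts of $M_\rho\,du$ and
$dy-(dM_\rho)u$ agree. Tested with $\psi\in X_N$, the coefficient of $dW^\ell$
in the latter is
\[
 \int\rho u\cdot(\sigma_\ell\cdot\nabla\psi)
 -\int\rho\,\sigma_\ell\cdot\nabla(u\cdot\psi)
 =-\int\rho\,q_\ell\cdot\psi .
\]
This proves the first claim.

The kinetic energy is $\frac12\langle y,M_\rho^{-1}y\rangle$. As a function of
$(y,M_\rho)$, its first and second derivatives in the direction
$(\dot y,\dot M)$ are
\[
 \langle u,\dot y\rangle-\tfrac12\langle u,\dot Mu\rangle
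 \qquad\text{and}\qquad
 \langle\dot y-\dot Mu,M_\rho^{-1}(\dot y-\dot Mu)\rangle .
\]
The first-order part of It\^o's formula is thus the right-hand side of
\eqref{eq:s2} with $\psi=u$, minus that of \eqref{eq:s1} with
$\varphi=\frac12|u|^2$. In this difference the convective and stochastic terms
cancel, and we find
\[
 d\int\tfrac12\rho|u|^2=\int\Bigl(Re\Div u-\bS:\nabla u-\nu\rho|\nabla u|^2
 +\frac12\sum_{\ell\in L_N}\rho|q_\ell|^2\Bigr)dt .
\]
By \eqref{eq:s4}, $q_\ell$ is an orthogonal projection in $L^2(\rho\,dx)$.
Together with \eqref{eq:cov}, this gives
\[
 \frac12\sum_{\ell\in L_N}\int\rho|q_\ell|^2=\nu_N\int\rho|\nabla u|^2
 -\frac12\sum_{\ell\in L_N}\int\rho\,|\sigma_\ell\cdot\nabla u-q_\ell|^2 .
\]
The result follows from \eqref{eq:Q}.
\end{proof}

For $\varphi\ge0$, introduce
\[
 \mathcal P=\frac{\bS:\nabla u}\theta,\qquad
 \mathcal D_h(f;\varphi)=\frac1{2h}\int\!\!\int_{\R^3}J_h(z)
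 \min\{\varphi(x),\varphi(x+z)\}\,|f(x+z)-f(x)|^2\,dz\,dx .
\]

\begin{lemma}[Local entropy inequality]\label{lem:entropy}
Let $f=K_2(\theta)$ and $0\le\varphi\in C^\infty(\T^3)$. Then
\begin{multline*}
 d\int\eta\varphi\ge\int\bigl(\eta u\cdot\nabla\varphi+\nu\eta\Delta\varphi
 +K_1(\theta)\Delta_h\varphi\bigr)dt
 +\sum_{\ell\in L_N}\int\eta\,\sigma_\ell\cdot\nabla\varphi\;dW^\ell\\
 +\Bigl(\int\varphi\mathcal P+\mathcal D_h(f;\varphi)\Bigr)dt,
\end{multline*}
in the sense that the difference of the two sides is the differential of a
nondecreasing process.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:chain} to $U=(\rho,e)$ and $\Phi=\eta$, modified outside
the range of $U$. The term with $\eps_N$ is nonnegative by concavity. Since
$\partial_e\eta=1/\theta$ and
$\eta-\rho\,\partial_\rho\eta-e\,\partial_e\eta=R\rho$, the first-order terms
add up to $-\Div(\eta u)$. Also $Q/\theta\ge\mathcal P$. It remains to show that
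\begin{equation}\label{eq:heat}
 \int\frac\varphi\theta\,\Delta_hK(\theta)\ge
 \mathcal D_h(f;\varphi)+\int K_1(\theta)\Delta_h\varphi .
\end{equation}
Let $(\theta,\varphi)$ and $(\theta',\varphi')$ be the values at $x$ and $x+z$,
and let $[\,\cdot\,]$ denote the second value minus the first. Since
$\int v\Delta_hw=-\frac1{2h}\iint J_h[v][w]$, it is enough to prove
\[
 -[K][\varphi/\theta]\ge\min\{\varphi,\varphi'\}[K_2]^2-[K_1][\varphi].
\]
This is symmetric in the two points, so we may assume $\varphi\le\varphi'$. The
left-hand side equals
\[
 \varphi\,[K]\Bigl(\frac1\theta-\frac1{\theta'}\Bigr)-[\varphi]\frac{[K]}{\theta'} .
\]
By the Cauchy--Schwarz inequality,
$[K](1/\theta-1/{\theta'})\ge[K_2]^2$. Moreover,
$[K_1]-[K]/\theta'=\int_\theta^{\theta'}\kappa(z)(1/z-1/\theta')\,dz\ge0$ for
either ordering of $\theta$ and $\theta'$. This proves \eqref{eq:heat}.
\end{proof}

Set $\Gamma=1+\int\mathcal P+\mathcal D_h(f;1)$. From now on, $C$ is
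independent of $N$ and $h$.

\begin{theorem}[Global solvability and pathwise stability]\label{thm:global}
Under Assumption~\ref{ass:main}, the scheme \eqref{eq:scheme} has a solution on
$[0,T]$. Almost surely, for all $t$,
\begin{gather}
 \int\rho=\bar\rho,\qquad\int\bigl(\tfrac12\rho|u|^2+\rho\theta\bigr)=E_N,
 \label{eq:cons}\\
 \int\rho\bigl(|\log\rho|+|\log\theta|\bigr)+\int_0^t\Gamma\,ds\le C .
 \label{eq:basic}
\end{gather}
There is also a constant $C_N\ge N$, independent of $h$, such that
$\|\rho\|_\infty+\|u\|_{C^1}\le C_N$.
\end{theorem}

\begin{proof}
We first work on $[0,S_A]$. Integrating \eqref{eq:s3} in space and adding
Lemma~\ref{lem:kinetic} gives conservation of energy, and \eqref{eq:s1} gives
conservation of mass. Lemma~\ref{lem:entropy} with $\varphi=1$ and
\eqref{eq:init} give
\[
 R\int\rho\log\rho+\int\rho(\log\theta)_-+\int_0^t(\Gamma-1)\,ds
 \le\int\rho(\log\theta)_+-\int\eta_0 .
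\]
Since $(\log\theta)_+\le\theta$ and $\rho|\log\rho|\le\rho\log\rho+1$, we
obtain \eqref{eq:basic}, with $C$ independent of $A$.

The nonnegative functions of mass $\bar\rho$ with $\int\rho\log\rho\le C$ form
a weakly compact subset of $L^1$. A nonzero element of $X_N$ vanishes only on a
null set. By compactness there is therefore $c_N>0$ such that
$\int\rho|v|^2\ge c_N\|v\|_2^2$ for all these $\rho$ and all $v\in X_N$. It
follows that $\|u\|_2^2\le2E_0/c_N$ on $[0,S_A]$. For $A^2>2E_0/c_N$ we conclude
that $S_A=T$. This choice of $A$ does not depend on $h$, and neither do the
resulting bounds on $u$ and $\rho$.
\end{proof}

\subsection{Uniform estimates}

We now fix
\[
 h=h_N:=C_N^{-2},\qquad p_t=\frac2{1+\lambda},\qquad p_x=\frac6{3+\lambda},
\]
and split $f=f^\flat+f^\sharp$ with $f^\flat=P_hf$.

\begin{lemma}\label{lem:uniform}
Almost surely, for almost every $t$,
\begin{align}
 \|f^\flat\|_{H^1}^2+h^{-1}\|f^\sharp\|_2^2&\le C\Gamma,\label{eq:u1}\\
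 \|u\|_{W^{1,p_x}}^{p_t}+\int|\bS|^{\frac{2b}{b+1+a}}&\le C\Gamma,\label{eq:u2}\\
 \int|\eta u|&\le C(1+\|\rho\|_\infty)^{1/10}\,\Gamma^{3/10}+C\Gamma^{1/2}.
 \label{eq:u3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:cons} and \eqref{eq:basic}, the set $\{\rho\ge\bar\rho/4\}$ has
measure at least $c>0$. By Chebyshev's inequality, $|u|+|f|\le C$ on a subset
of measure at least $c/2$. Hence the mean value of $u$ is at most
$C(1+\|u-\int u\|_1)$ in modulus, and likewise for $f$.

In Fourier variables,
\[
 \mathcal D_h(f;1)=\sum_\xi h^{-1}\bigl(1-\mathrm e^{-h|\xi|^2}\bigr)|\hat f(\xi)|^2 .
\]
This dominates each of $\|\nabla f^\flat\|_2^2$,
$h^{-1}\|f^\sharp\|_2^2$, and $\frac12\|f-\int f\|_2^2$. Thus \eqref{eq:u1}
holds.

We have $\bS:\nabla u=\frac\mu2|\bD u|^2+\zeta(\Div u)^2$. By
Assumption~\ref{ass:main} and \eqref{eq:f},
\[
 |\bD u|\le C\mathcal P^{1/2}(1+|f|)^\lambda,\qquad
 |\bS|\le C\mathcal P^{1/2}(1+|f|)^{(1+a)/b}.
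\]
The bound for $\bS$ follows from Young's inequality and \eqref{eq:u1}. On the
set $\{|f^\sharp|\le1\}$, we use $\frac1{p_x}=\frac12+\frac\lambda6$ and
$H^1\subset L^6$ to bound the $L^{p_x}$ norm of $\bD u$ by
$C\Gamma^{(1+\lambda)/2}$. The complementary set has measure at most
$Ch\Gamma$. Since $\frac12\le\frac1{p_x}\le\frac1{p_t}$, it contributes at most
\[
 CC_N(h\Gamma)^{1/p_x}\le C\Gamma^{1/p_t}.
\]
Korn's inequality $\|\nabla u\|_{p_x}\le C\|\bD u\|_{p_x}$ on the torus now
gives \eqref{eq:u2}. (It follows from the Calder\'on--Zygmund estimate, as
$\Div\bD u=\Delta u+\frac13\nabla\Div u$.)

For \eqref{eq:u3}, the energy bound gives
\[
 \Bigl(\int|\eta u|\Bigr)^2\le C\int\rho\bigl(\log^2\rho+\log^2\theta\bigr).
\]
The first term on the right is at most $C\log^2(2+\|\rho\|_\infty)$. By
\eqref{eq:f} we may write $|\log\theta|=\phi_1+\phi_2$, with
$0\le\phi_1\le C|f^\flat|$ and $0\le\phi_2\le C|f^\sharp|$. Then
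$\int\rho\phi_2^2\le CC_Nh\Gamma\le C\Gamma$. By H\"older's inequality and
\eqref{eq:basic},
\[
 \int\rho\phi_1^2\le\Bigl(\int\rho\phi_1\Bigr)^{4/5}
 \Bigl(\int\rho\phi_1^6\Bigr)^{1/5}\le C\|\rho\|_\infty^{1/5}\,\Gamma^{3/5}.
 \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:flux}
The solutions of the scheme satisfy Assumption~\ref{ass:model} uniformly in
$N$, and
\begin{equation}\label{eq:pstar}
 p_*=\frac{1-\lambda-4\alpha}{3(1+\lambda)}>\frac17 .
\end{equation}
Moreover, $\int|\eta u|$ is bounded in $L^{1+\delta}(\Omega\times(0,T))$ for
some $\delta>0$.
\end{corollary}

\begin{proof}
The inequality in \eqref{eq:pstar} is equivalent to
$\alpha<(2-5\lambda)/14$. In particular $p_*>0$, which is the condition on
$\alpha$ in Assumption~\ref{ass:model}. The bound on $g$ follows from
\eqref{eq:basic} and \eqref{eq:u2}. Take $\frac17<p<p_*$ in
Theorem~\ref{thm:Linfty}. Then $\frac1{10p}+\frac3{10}<1$, so the last claim
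follows from \eqref{eq:u3} and H\"older's inequality.
\end{proof}

\section{Convergence to a weak solution}\label{sec:limit}

We use the formulation of \cite{FN}, written in It\^o form.

\begin{definition}[Weak martingale solution]\label{def:sol}
A weak martingale solution of \eqref{eq:NSF} consists of a stochastic basis,
independent Wiener processes $\{W^\ell\}_{\ell\in L}$, and progressively
measurable $(\rho,u,\theta)$, with $\rho,\theta>0$ almost everywhere, such that
the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item Almost surely,
$\rho|u|^2,\rho\theta,\eta\in L^\infty(0,T;L^1)$,
$u,\theta\in L^1(0,T;W^{1,1})$, and $\bS$, $\eta u$,
$\kappa\nabla\theta/\theta$, $\Sigma$ are integrable on $(0,T)\times\T^3$.

\item The processes $\rho$ and $\rho u$ have versions that are weakly
continuous in $L^1$ and start from $\rho_0$ and $\rho_0u_0$. They satisfy
\eqref{eq:s1} and \eqref{eq:s2}, with $L$ in place of $L_N$ and
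$e=\rho\theta$, for all smooth $\varphi$ and $\psi$.

\item Almost surely, $\int(\frac12\rho|u|^2+\rho\theta)=E_0$ for almost every
$t$.

\item For all nonnegative $\varphi\in C^\infty(\T^3)$ and
$\chi\in C_c^1([0,T))$, almost surely,
\begin{equation}\label{eq:EI}
 -\int_0^T\chi'\,\mathcal S_\varphi\,dt\ge\int_0^T\chi\int\varphi\,\Sigma\,dt,
\end{equation}
where $\Sigma$ is defined in \eqref{eq:entropy} and
\begin{multline*}
 \mathcal S_\varphi(t)=\int(\eta(t)-\eta_0)\varphi
 -\int_0^t\!\!\int\Bigl(\Bigl(\eta u-\frac{\kappa\nabla\theta}\theta\Bigr)
 \cdot\nabla\varphi+\nu\eta\Delta\varphi\Bigr)ds\\
 -\sum_{\ell\in L}\int_0^t\!\!\int\eta\,\sigma_\ell\cdot\nabla\varphi\;dW^\ell .
\end{multline*}
\end{enumerate}
\end{definition}

From here on the solutions of the scheme carry the index $N$, and
$m_N=\rho_Nu_N$.

\subsection{Compactness}

\begin{lemma}\label{lem:tight}
The laws of $(\rho_N,m_N,\eta_N,W)$ are tight on the Polish space
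\[
 C([0,T];H^{-3})\times C([0,T];H^{-3})\times L^2(0,T;H^{-3})\times C([0,T])^L .
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:global}, the first three components are bounded in
$L^1\subset H^{-2}$, uniformly in $\omega$, $t$ and $N$. It therefore suffices
to prove tightness of each Fourier coefficient, in $C([0,T])$ for $\rho_N,m_N$
and in $L^2(0,T)$ for $\eta_N$.

For a fixed test function, all stochastic integrands in \eqref{eq:s1},
\eqref{eq:s2} and Lemma~\ref{lem:entropy} are uniformly bounded in $\ell^2$.
The integrals are thus tight in $C([0,T])$ by Kolmogorov's criterion. By
\eqref{eq:cons} and \eqref{eq:u2}, the drifts in \eqref{eq:s1} and
\eqref{eq:s2} are bounded in $L^{1+\delta}(0,T)$ for some $\delta>0$. As a
given trigonometric polynomial lies in $X_N$ for all but finitely many $N$,
this settles $\rho_N$ and $m_N$.

For $\varphi\ge0$, Lemma~\ref{lem:entropy} expresses $\int\eta_N\varphi$ as the
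sum of its initial value, a stochastic integral, the time integral of
\[
 \int\bigl(\eta_Nu_N\cdot\nabla\varphi+\nu\eta_N\Delta\varphi
 +K_1(\theta_N)\Delta_{h_N}\varphi\bigr),
\]
and a nondecreasing process starting from zero. The displayed quantity is
bounded in $L^1(\Omega\times(0,T))$, by Corollary~\ref{cor:flux},
\eqref{eq:f}, \eqref{eq:u1}, and
$\|\Delta_h\varphi\|_\infty\le\|\Delta\varphi\|_\infty$. Hence the
nondecreasing process has bounded expectation at time $T$. Since $BV(0,T)$
embeds compactly into $L^2(0,T)$, tightness follows. Every smooth real function
is a difference of two nonnegative ones, so the proof is complete.
\end{proof}

By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and a
new probability space on which
\[
 (\rho_N,m_N,\eta_N,W_N)\to(\rho,m,\eta,W)\qquad\text{almost surely}
\]
in the space of Lemma~\ref{lem:tight}, the laws of the approximations being
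unchanged. The fields $u_N$ and $\theta_N$ are Borel functions of
$(\rho_N,m_N,\eta_N)$. All the estimates above remain valid, as do
\eqref{eq:s1}, \eqref{eq:s2} and Lemma~\ref{lem:entropy} with $W_N$ in place of
$W$; see \cite[Sec.~2.9]{BFH} for this standard transfer.

Let $\{\F_t\}$ be the augmented filtration generated by
$(\rho,m,\int_0^\cdot\eta\,ds,W)$. Independence of future Wiener increments
from the past is preserved in the limit, so the $W^\ell$ are independent
$\{\F_t\}$-Wiener processes. The process $\eta$ has a progressively measurable
version, obtained from backward difference quotients of its time integral.

By \eqref{eq:cons} and \eqref{eq:basic}, the functions $\rho_N(t)$ and $m_N(t)$
are equi-integrable. So they converge weakly in $L^1$ for every $t$, and the
limits are weakly continuous in $L^1$. Passing to a further subsequence, we
also have $\eta_N(t)\to\eta(t)$ in $H^{-3}$ for almost every $(\omega,t)$.

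Below, ``in measure'' refers to $\P\otimes dt$. Fix $r$ as in
Section~\ref{sec:model}, and put
\[
 \Xi_N=\|\rho_N\|_\infty+\|\beta_1(\rho_N)\|_{H^r}+\Gamma_N .
\]
By Corollary~\ref{cor:vac}, Theorem~\ref{thm:Linfty}, and \eqref{eq:basic},
$\sup_N\E\int_0^T\Xi_N^{1/7}dt<\infty$. For fixed $(\omega,t)$, call a
subsequence \emph{good} if $\Xi_N(\omega,t)$ is bounded along it. By Fatou's
lemma, good subsequences exist for almost every $(\omega,t)$. We shall use the
following principle:
\begin{equation}\label{eq:principle}
 \text{if, for a.e.\ $(\omega,t)$, $X_N\to0$ along all good subsequences,
 then $X_N\to0$ in measure.}
\end{equation}
Indeed, $X_N\one_{\Xi_N\le M}\to0$ almost everywhere for each $M$, while
$\{\Xi_N>M\}$ has measure at most $CM^{-1/7}$.

\begin{lemma}[Absence of vacuum]\label{lem:density}
We have $\rho_N\to\rho$ in $L^1(\Omega\times(0,T)\times\T^3)$, and $\rho>0$
almost everywhere. Moreover, with $V_\delta^N=\int\delta/(\delta+\rho_N)$,
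\begin{equation}\label{eq:novac}
 \lim_{\delta\to0}\,\limsup_{N\to\infty}\,\E\sup_{t\le T}V_\delta^N(t)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Along a good subsequence, $\rho_N(t)$ is bounded and $\beta_1(\rho_N(t))$ is
precompact in $L^2$. Hence $\rho_N(t)\to\rho(t)$ in $L^2$. The first claim
follows from \eqref{eq:principle} and conservation of mass.

Let $N\to\infty$ and then $\delta\to0$ in Corollary~\ref{cor:vac}. By lower
semicontinuity, $w=\one_{\rho(t)>0}$ belongs to $H^r$ for almost every
$(\omega,t)$. Since $w$ takes only the values $0$ and $1$, and $2r>1$,
\[
 \|w(\cdot+z)-w\|_1=\|w(\cdot+z)-w\|_2^2\le C|z|^{2r}\|w\|_{H^r}^2=o(|z|).
\]
Thus $\nabla w=0$ in distributions; this is a classical observation, see
\cite{Br}. As the mass is positive, $w\equiv1$.

For $0<\tau<T$, averaging the second bound in Corollary~\ref{cor:vac} over
$s\in(t-\tau,t)$, or taking $s=0$ if $t\le\tau$, gives
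\[
 \sup_{t\le T}V_\delta^N(t)\le V_\delta^N(0)
 +\frac1\tau\int_0^TV_\delta^N\,dt+C\tau^{1-1/p_t}.
\]
By Jensen's inequality, $V_\delta^N(0)\le\int\delta/(\delta+\rho_0)$. Take
expectations and let $N\to\infty$, $\delta\to0$, and $\tau\to0$, in this order.
Since $\rho_0$ and $\rho$ are positive almost everywhere, \eqref{eq:novac}
follows.
\end{proof}

\begin{lemma}[Strong convergence]\label{lem:strong}
There are progressively measurable $u$ and $\theta>0$ with $m=\rho u$ and
$\eta=\eta(\rho,\rho\theta)$. With $f=K_2(\theta)$, we have
$(u_N,f_N)\to(u,f)$ in $L^2(\T^3)$ in measure. The sequences
\begin{equation}\label{eq:list}
 m_N,\qquad\rho_Nu_N\otimes u_N,\qquad\rho_N\theta_N,\qquad\eta_N,\qquad
 \eta_Nu_N,\qquad K_1(\theta_N)
\end{equation}
converge in $L^1(\Omega\times(0,T)\times\T^3)$ to the same expressions in
$(\rho,u,\theta)$.
\end{lemma}

\begin{proof}
Fix $(\omega,t)$ outside a null set, and take a good subsequence. By
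\eqref{eq:u1}, \eqref{eq:u2}, and $h_N\to0$, the pairs $(u_N,f_N)$ are
precompact in $L^2$. Let $(u^*,K_2(\theta^*))$ be a limit point. Along the
corresponding subsequence, $\rho_N$ is bounded and converges in $L^2$, and
$\log\theta_N\to\log\theta^*$ in $L^2$. Hence $m_N$ and $\eta_N$ converge in
$L^2$, and
\[
 m=\rho u^*,\qquad\eta=\rho\log\theta^*-R\rho\log\rho .
\]
Because $\rho>0$, these identities determine $u^*$ and $\theta^*$ uniquely as
functions of $(\rho,m,\eta)$. We call them $u$ and $\theta$. It follows that
$(u_N,f_N)\to(u,f)$ in $L^2$ along every good subsequence. By \eqref{eq:f} and
$b>1$, the quantities in \eqref{eq:list} then converge in $L^1(\T^3)$ along
every good subsequence. By \eqref{eq:principle}, all these convergences hold in
measure.

It remains to check that the $L^1(\T^3)$ norms of the sequences in
\eqref{eq:list} are uniformly integrable on $\Omega\times(0,T)$. The first four
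are bounded, and the fifth is covered by Corollary~\ref{cor:flux}. For the last
one, it suffices by \eqref{eq:f} to consider $\|f_N\|_2^2$. From \eqref{eq:u1}
and $H^1\subset L^6$,
\[
 \|f_N\|_2^2\le M^2+C\bigl(|\{|f_N|>M\}|^{2/3}+h_N\bigr)\Gamma_N .
\]
Let $\Psi(M)=\inf\{z+|\log z|:|K_2(z)|>M\}$, which tends to infinity with $M$.
We split according to whether $\rho_N<\delta$, and use \eqref{eq:cons} and
\eqref{eq:basic}:
\[
 |\{|f_N|>M\}|\le2V_\delta^N+\frac C{\delta\,\Psi(M)} .
\]
The integral $\int_0^T\Gamma_N\,dt$ is bounded pathwise. Therefore
\eqref{eq:novac} gives
\[
 \lim_{M\to\infty}\limsup_{N\to\infty}\,
 \E\int_0^T\bigl(\|f_N\|_2^2-M^2\bigr)_+\,dt=0,
\]
which is the required uniform integrability.
\end{proof}

\subsection{The existence theorem}

\begin{theorem}[Global weak solutions for the ideal gas]\label{thm:main}
Suppose Assumption~\ref{ass:main} holds, and let $R,D,T>0$ be arbitrary. Then
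\eqref{eq:NSF} has a weak martingale solution in the sense of
Definition~\ref{def:sol}. This solution has the following further properties.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item Almost surely, $|\{\rho(t)=0\}|=0$ for every $t\in[0,T]$.
\item For every $0<p<\frac{1-\lambda-4\alpha}{3(1+\lambda)}$, we have
$\E\int_0^T\|\rho(t)\|_\infty^p\,dt<\infty$.
\item For almost every $(\omega,t)$, we have $\rho(t)\in H^r(\T^3)$ for all
$r<1-\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that the limit constructed above is such a solution. Unless stated
otherwise, Lebesgue spaces are taken over $\Omega\times(0,T)\times\T^3$.

\emph{The viscous terms.} By \eqref{eq:u2} and Lemma~\ref{lem:strong},
$u_N\rightharpoonup u$ in $L^{p_t}(\Omega\times(0,T);W^{1,p_x})$. Along a
subsequence, $\theta_N\to\theta$ almost everywhere. By Egorov's theorem, off a
set of arbitrarily small measure this convergence is uniform and $\theta$ stays
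in a compact subset of $(0,\infty)$. This identifies the weak limit of every
expression that is linear in $\nabla u_N$ with coefficients continuous in
$\theta_N$, provided it is bounded in some $L^p$ with $p>1$. Since $b>1+a$,
\eqref{eq:u2} gives $\bS_N\rightharpoonup\bS$ in $L^{2b/(b+1+a)}$. By
\eqref{eq:basic}, we also have, weakly in $L^2$,
\begin{equation}\label{eq:visc}
 \sqrt{\frac{\mu(\theta_N)}{\theta_N}}\,\bD u_N\rightharpoonup
 \sqrt{\frac{\mu(\theta)}\theta}\,\bD u,\qquad
 \sqrt{\frac{\zeta(\theta_N)}{\theta_N}}\,\Div u_N\rightharpoonup
 \sqrt{\frac{\zeta(\theta)}\theta}\,\Div u .
\end{equation}

\emph{The heat conduction terms.} By \eqref{eq:u1},
$f\in L^2(\Omega\times(0,T);H^1)$. The derivatives of $\theta$ and
$K_1(\theta)$ with respect to $f$ are $\theta/\sqrt\kappa$ and $\sqrt\kappa$.
Both are bounded by $C(1+|f|)$. The chain rule thus shows that $\theta$ and
$K_1(\theta)$ lie in $L^1(0,T;W^{1,1})$ almost surely, with
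\[
 \nabla K_1(\theta)=\frac{\kappa\nabla\theta}\theta,\qquad
 |\nabla f|^2=\frac{\kappa|\nabla\theta|^2}{\theta^2}.
\]
As in \cite{BBM}, consider the difference quotients
\[
 F_N=h_N^{-1/2}\bigl(f_N(t,x+h_N^{1/2}z)-f_N(t,x)\bigr).
\]
By \eqref{eq:basic}, they are bounded in $L^2$ with respect to
$d\P\,dt\,dx\,J_1(z)\,dz$. Testing against functions that are smooth in $x$ and
compactly supported in $z$, we see that $F_N\rightharpoonup z\cdot\nabla f$.
The weights $\min\{\varphi(x),\varphi(x+h_N^{1/2}z)\}$ converge to $\varphi(x)$
pointwise and boundedly. Also
$\frac12\int_{\R^3}J_1(z)|z\cdot\nabla f|^2dz=|\nabla f|^2$. Combining this
with \eqref{eq:visc}, we obtain, for every event $\Omega'$ and all
$\varphi,\chi$ as in Definition~\ref{def:sol},
\begin{equation}\label{eq:lsc}
 \liminf_{N\to\infty}\E\Bigl[\one_{\Omega'}\int_0^T\chi
 \Bigl(\int\varphi\mathcal P_N+\mathcal D_{h_N}(f_N;\varphi)\Bigr)dt\Bigr]
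 \ge\E\Bigl[\one_{\Omega'}\int_0^T\chi\int\varphi\,\Sigma\,dt\Bigr].
\end{equation}
In particular $\Sigma$ is integrable. The remaining bounds in (i) follow from
Theorem~\ref{thm:global} and Lemma~\ref{lem:strong}.

\emph{The stochastic integrals.} The functions $\rho_N$, $m_N$, $\eta_N$ are
uniformly bounded in $L^1(\T^3)$ and converge there in measure. Since
$\sum_\ell\|\sigma_\ell\|_\infty^2<\infty$, the stochastic integrands, extended
by zero for $\ell\notin L_N$, converge in $L^2(\Omega\times(0,T);\ell^2)$. By
Lemma~\ref{lem:DGT} the integrals converge in probability in $L^2(0,T)$. Being
bounded in $L^2(\Omega\times(0,T))$, they converge in $L^1(\Omega\times(0,T))$.

\emph{The balance laws.} Let $\psi$ be a trigonometric polynomial. Every term
in the time-integrated forms of \eqref{eq:s1} and \eqref{eq:s2} now converges
at least weakly in $L^1(\Omega\times(0,T))$. The limit identities hold for
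almost every $(\omega,t)$, and then almost surely for all $t$ by continuity.
They extend to all smooth $\psi$ by density. The initial values converge by
construction, so (ii) holds. Property (iii) follows from \eqref{eq:init},
\eqref{eq:cons}, and Lemma~\ref{lem:strong}.

For (iv), multiply the inequality of Lemma~\ref{lem:entropy} by $\chi$ and
integrate by parts in time. By \eqref{eq:init}, the inequality is preserved if
$\eta_N(0)$ is replaced by $P_{1/N}\eta_0$, which tends to $\eta_0$ in
$L^1(\T^3)$. Since $\Delta_{h_N}\varphi\to\Delta\varphi$ uniformly, the terms
other than the entropy production converge in $L^1(\Omega)$ to the left-hand
side of \eqref{eq:EI}. Now \eqref{eq:lsc} gives \eqref{eq:EI} in expectation
over every event $\Omega'$, and hence almost surely.

\emph{The further properties.} For every $t$, convexity and weak convergence in
$L^1(\T^3)$ give
\[
 |\{\rho(t)=0\}|\le\int\frac\delta{\delta+\rho(t)}
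 \le\liminf_{N\to\infty}\,\sup_{s\le T}V_\delta^N(s).
\]
Thus (a) follows from \eqref{eq:novac} and Fatou's lemma. Similarly,
$\|\rho(t)\|_\infty\le\liminf_N\|\rho_N(t)\|_\infty$, so (b) follows from
Theorem~\ref{thm:Linfty} and \eqref{eq:pstar}. By Corollary~\ref{cor:vac} and
lower semicontinuity, $\beta_1(\rho(t))\in H^r$ for almost every $(\omega,t)$
and every $r<1-\alpha$. When $\rho(t)$ is bounded, it is a Lipschitz function
of $\beta_1(\rho(t))$, which proves (c).
\end{proof}

\subsection{Concluding remarks}

The density estimates of Section~\ref{sec:model} need only
$\alpha<(1-\lambda)/4$. The stronger condition in \eqref{eq:range} makes the
entropy flux integrable. The difficulty there comes from cold and dense
regions, where the entropy of an ideal gas is not bounded below. We do not know
whether this condition is necessary.

The hypothesis $b>1+a$ provides the integrability of the stress, and it
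excludes a constant heat conductivity. That case, uniqueness, and the limit
$D\to0$ are not addressed by our argument.

\appendix

\section{Local well-posedness of the scheme}\label{sec:app}

Fix $N$, $h$, and $A>\|u(0)\|_2$. We use the unknown
$U=(\rho,e,y)\in H=L^2\times L^2\times X_N$, where $y$ stands for $M_\rho u$,
and we take $V=H^1\times H^1\times X_N$. Let $\pi_A$ be the metric projection
of $X_N$ onto the closed ball of radius $A$. For a large $\Lambda$, let
$\tilde\rho$ and $\tilde e$ be the truncations of $\rho$ and $e$ to
$[\Lambda^{-1},\Lambda]$, and put
\[
 \tilde\theta=\tilde e/\tilde\rho,\qquad
 \tilde u=\pi_A\bigl(M_{\tilde\rho}^{-1}\pi_{\Lambda A}\,y\bigr).
\]
Replace the left-hand side of \eqref{eq:s2} by $d\int y\cdot\psi$. In
\eqref{eq:s4} and on the right-hand sides of \eqref{eq:s1}--\eqref{eq:s3},
replace $(\rho,e,\theta,u)$ by $(\tilde\rho,\tilde e,\tilde\theta,\tilde u)$.
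The only exceptions are the linear terms $\nu\Delta$ and
$\sigma_\ell\cdot\nabla$ in \eqref{eq:s1} and \eqref{eq:s3}, which are left
unchanged.

We have $M_{\tilde\rho}\ge\Lambda^{-1}$, and all norms on $X_N$ are equivalent.
So $\tilde u$ and $\tilde q_\ell$ are bounded Lipschitz maps from $H$ to $X_N$.
The truncated fluxes and sources are therefore Lipschitz from $H$ to $L^2$, and
the coefficients of the equation for $y$ are Lipschitz from $H$ to $X_N$. By
\eqref{eq:cov}, the linear terms contribute
$-2\eps_N(\|\nabla\rho\|_2^2+\|\nabla e\|_2^2)$ to the monotonicity condition.
Theorem~\ref{thm:var} gives a unique global solution of the truncated system.

We remove the truncation of $\rho$ and $e$ by comparison. Let $z$ be a scalar
variational solution of \eqref{eq:generic} such that
\begin{equation}\label{eq:comp}
 z(0)\le0,\qquad|F|\le C|z|,\qquad G\le C(z_++P_hz_+)\ \text{ on }\{z>0\}.
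\end{equation}
Apply Lemma~\ref{lem:chain} to $C^2$ approximations of $z_+^2$. In the limit,
\[
 \frac d{dt}\|z_+\|_2^2+2\eps_N\|\nabla z_+\|_2^2
 \le C\|z_+\|_2\|\nabla z_+\|_2+C\|z_+\|_2^2 .
\]
Gronwall's inequality gives $z\le0$. The size of $C$ plays no role, so it may
depend on $\Lambda$ and $h$.

Let $A_1=A_1(N,A)$ be a bound for $\|\Div\tilde u\|_\infty$, and put
\[
 \rho^+(t)=\mathrm e^{A_1t}\max\rho(0),\qquad
 \rho^-(t)=\mathrm e^{-A_1t}\min\rho(0).
\]
Take $\Lambda$ so large that $\rho^\pm\in[\Lambda^{-1},\Lambda]$ on $[0,T]$.
The function $z=\rho-\rho^+$ satisfies \eqref{eq:comp} with
\[
 F=-(\tilde\rho-\rho^+)\tilde u,\qquad G=-\rho^+(\Div\tilde u+A_1)\le0 .
\]
The function $\rho^--\rho$ is treated in the same way. Hence
$\rho^-\le\rho\le\rho^+$ and $\tilde\rho=\rho$.

These bounds and \eqref{eq:s4} control $\|\tilde q_\ell\|_\infty$. Since
$a\le1$, we get $0\le\tilde Q\le A_2\rho(1+\tilde\theta)$, with $A_2$
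independent of $\Lambda$ and $h$. Define $\theta^\pm$ by
\[
 \dot\theta^+=RA_1\theta^++A_2(1+\theta^+),\qquad
 \dot\theta^-=-RA_1\theta^-,
\]
with $\theta^+(0)=\max\theta(0)$ and $\theta^-(0)=\min\theta(0)$. We also
require of $\Lambda$ that $\rho^-\theta^-\ge\Lambda^{-1}$ and
$\rho^+\theta^+\le\Lambda$ on $[0,T]$. The function $z=e-\theta^+\rho$ solves
\eqref{eq:generic} with
\[
 F=-\rho(\tilde\theta-\theta^+)\tilde u,\qquad
 G=\bigl(-R\tilde e\Div\tilde u+\tilde Q-\dot\theta^+\rho\bigr)
 +\frac{P_h-I}h\bigl(K(\tilde\theta)-K(\theta^+)\bigr).
\]
The quantity $\rho(\tilde\theta-\theta^+)=\tilde e-\theta^+\rho$ lies between
$0$ and $z$. On $\{z>0\}$, the first part of $G$ is therefore at most
$(RA_1+A_2)z$, and the second is at most $CP_hz_+$. Thus \eqref{eq:comp} holds
and $e\le\theta^+\rho$. For $z=\theta^-\rho-e$, the corresponding first part is
\[
 R\tilde e\Div\tilde u-\tilde Q+\dot\theta^-\rho
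 \le RA_1\rho(\tilde\theta-\theta^-),
\]
which is nonpositive on $\{z>0\}$. The second part is again at most $CP_hz_+$
there. Hence $e\ge\theta^-\rho$, and so $\tilde e=e$.

Finally, $u:=M_\rho^{-1}y$ is a continuous adapted process. As long as
$\|u\|_2\le A$, we have $\|y\|_2\le\Lambda A$ and therefore $\tilde u=u$. Up to
the time $S_A$, the solution of the truncated system thus solves
\eqref{eq:scheme}. The bounds $\rho^\pm$ and $\theta^\pm$ do not depend on $h$.

\begin{thebibliography}{99}
\small

\bibitem{Ag} A.~Agresti. On the absence of blow-up in the 3D Navier--Stokes
equations with transport noise. arXiv:2607.15140.

\bibitem{BBM} J.~Bourgain, H.~Brezis, and P.~Mironescu. Another look at Sobolev
spaces. In \emph{Optimal Control and Partial Differential Equations}. IOS
Press, 2001.

\bibitem{BF} D.~Breit and E.~Feireisl. Stochastic Navier--Stokes--Fourier
equations. \emph{Indiana Univ. Math. J.} 69, 2020.

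\bibitem{BFH} D.~Breit, E.~Feireisl, and M.~Hofmanov\'a. \emph{Stochastically
Forced Compressible Fluid Flows}. De Gruyter, 2018.

\bibitem{BFHM} D.~Breit, E.~Feireisl, M.~Hofmanov\'a, and P.~B. Mucha.
Compressible fluids excited by space-dependent transport noise.
arXiv:2504.10256.

\bibitem{BFHZ} D.~Breit, E.~Feireisl, M.~Hofmanov\'a, and E.~Zatorska.
Compressible Navier--Stokes system with transport noise. \emph{SIAM J. Math.
Anal.} 54, 2022.

\bibitem{BD} D.~Bresch and B.~Desjardins. On the existence of global weak
solutions to the Navier--Stokes equations for viscous compressible and heat
conducting fluids. \emph{J. Math. Pures Appl.} 87, 2007.

\bibitem{Br} H.~Brezis. How to recognize constant functions. Connections with
Sobolev spaces. \emph{Russian Math. Surveys} 57, 2002.

\bibitem{CK} T.~Christiansen and K.~H. Karlsen. Structure-preserving LDG
methods for linear and nonlinear transport equations with gradient noise.
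arXiv:2605.02460.

\bibitem{CM} M.~Coghi and M.~Maurelli. Existence and uniqueness by Kraichnan
noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216.

\bibitem{DGT} A.~Debussche, N.~Glatt-Holtz, and R.~Temam. Local martingale and
pathwise solutions for an abstract fluids model. \emph{Physica D} 240, 2011.

\bibitem{DHV} A.~Debussche, M.~Hofmanov\'a, and J.~Vovelle. Degenerate
parabolic stochastic partial differential equations: quasilinear case.
\emph{Ann. Probab.} 44, 2016.

\bibitem{DGP} T.~D. Drivas, L.~Galeati, and U.~Pappalettera. Anomalous
dissipation and regularization in isotropic Gaussian turbulence. Preprint,
2025.

\bibitem{Fe} E.~Feireisl. \emph{Dynamics of Viscous Compressible Fluids}.
Oxford University Press, 2004.

\bibitem{FN} E.~Feireisl and A.~Novotn\'y. \emph{Singular Limits in
Thermodynamics of Viscous Fluids}. Birkh\"auser, 2009.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, and H.~Petzeltov\'a. On the existence
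of globally defined weak solutions to the Navier--Stokes equations. \emph{J.
Math. Fluid Mech.} 3, 2001.

\bibitem{FKP} U.~S. Fjordholm, K.~H. Karlsen, and P.~H.~C. Pang. Convergent
finite difference schemes for stochastic transport equations. \emph{SIAM J.
Numer. Anal.} 63, 2025.

\bibitem{FL} F.~Flandoli and E.~Luongo. \emph{Stochastic Partial Differential
Equations in Fluid Mechanics}. Springer, 2023.

\bibitem{FS} R.~L. Frank and R.~Seiringer. Non-linear ground state
representations and sharp Hardy inequalities. \emph{J. Funct. Anal.} 255, 2008.

\bibitem{GGM} L.~Galeati, F.~Grotto, and M.~Maurelli. Anomalous regularization
in Kraichnan's passive scalar model. arXiv:2407.16668.

\bibitem{GLP} L.~Galeati, E.~Luongo, and U.~Pappalettera. Anomalous properties
of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

\bibitem{GP} J.-L. Guermond and B.~Popov. Viscous regularization of the Euler
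equations and entropy principles. \emph{SIAM J. Appl. Math.} 74, 2014.

\bibitem{Ho} D.~Hoff. Discontinuous solutions of the Navier--Stokes equations
for multidimensional flows of heat-conducting fluids. \emph{Arch. Ration. Mech.
Anal.} 139, 1997.

\bibitem{HPZ} G.~Hong, H.~Peng, and C.~Zhu. Global renormalized finite-energy
weak solutions to the three-dimensional compressible Navier--Stokes system on
tori for $\gamma>4/3$. arXiv:2611.25843.

\bibitem{HWW} E.~P. Hsu, Y.~Wang, and Z.~Wang. Stochastic De Giorgi iteration
and regularity of stochastic partial differential equations. \emph{Ann.
Probab.} 45, 2017.

\bibitem{HL} X.~Huang and J.~Li. Global classical and weak solutions to the
three-dimensional full compressible Navier--Stokes system with vacuum and large
oscillations. \emph{Arch. Ration. Mech. Anal.} 227, 2018.

\bibitem{Kh} R.~Z. Khasminskii. On positive solutions of the equation
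$\mathfrak Au+Vu=0$. \emph{Theory Probab. Appl.} 4, 1959.

\bibitem{Kr} R.~H. Kraichnan. Small-scale structure of a scalar field convected
by turbulence. \emph{Phys. Fluids} 11, 1968.

\bibitem{Li} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~2:
Compressible Models}. Oxford University Press, 1998.

\bibitem{LR} W.~Liu and M.~R\"ockner. \emph{Stochastic Partial Differential
Equations: An Introduction}. Springer, 2015.

\bibitem{LZ} Y.~Liu and P.~Zhang. Compactness from fractional momentum bounds
and weak solutions of the compressible Navier--Stokes equations.
arXiv:2611.27830.

\bibitem{LT} D.~Luo and B.~Tang. Anomalous regularity and scaling limit by
rough transport noise for stochastic 2D fluid models on the torus.
arXiv:2611.12003.

\bibitem{MN} A.~Matsumura and T.~Nishida. The initial value problem for the
equations of motion of viscous and heat-conductive gases. \emph{J. Math. Kyoto
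Univ.} 20, 1980.

\bibitem{Ro} K.~Rowan. The Obukhov--Corrsin spectrum of passive scalar
turbulence through anomalous regularization. arXiv:2512.02853.

\end{thebibliography}

\end{document}
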